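\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Y}{\mathbb Y}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbf V}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\pr}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\op}{\mathrm{op}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Polynomial averages in nilpotent groups of arbitrary step]{Averages along polynomial sequences in nilpotent groups of arbitrary step: $L^p$ estimates and pointwise convergence}
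\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that discrete singular and maximal Radon transforms along polynomial maps from $\Z^k$ to a nilpotent group of any step are bounded on $L^p$ for all $1<p<\infty$. We also prove variational and jump inequalities, which give the polynomial pointwise ergodic theorem for all nilpotent groups. The range of $p$ is sharp: the discrete Hilbert transform along the parabola is not of weak type $(1,1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be a nilpotent group acting by measure-preserving transformations on a $\sigma$-finite measure space $X$. The basic example is a countable group acting on itself by left translations. Let $\Omega\subseteq[-1,1]^k$ be a convex set which contains $0$ and has nonempty interior, and let $\Omega_N=N\Omega\cap\Z^k$. Given a polynomial map $A:\Z^k\to\G$ (Definition \ref{def}) and a Calder\'on--Zygmund kernel $K$ (see \eqref{CZ}), define, for $N=1,2,\ldots$,
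\[
M_Nf(x)=\frac1{|\Omega_N|}\sum_{n\in\Omega_N}f(A(n)^{-1}x),\qquad
H_Nf(x)=\sum_{|n|\le N}K(n)f(A(n)^{-1}x).
\]
Ionescu, Magyar and Wainger \cite{IMW} posed three problems about these operators for $p=2$, $k=1$, and pointed out their extensions to $1<p<\infty$, $k\ge1$.
\medskip

{\bf Problem 1.} (Maximal Radon transforms) Is $f\mapsto\sup_N|M_Nf|$ bounded on $L^p$?
\medskip

{\bf Problem 2.} (Pointwise ergodic theorems) Does $M_Nf$ converge almost everywhere for $f\in L^p$?
\medskip

{\bf Problem 3.} (Singular Radon transforms) Are the $H_N$ uniformly bounded on $L^p$?
\medskip

For commutative groups the first two problems go back to Bourgain \cite{Bo}. The third was solved in \cite{ArOs} for $p=2$, $k=1$, and by Ionescu and Wainger \cite{IW} in general. Maximal truncations, variations and jumps are treated in \cite{MST,MSZ2}.

In the non-commutative case, after results for special polynomial maps such as \cite{IMSW}, the main theorem of \cite{IMW} solved Problem 3 for step $2$, $p=2$ and $k=1$. Ionescu, Magyar, Mirek and Szarek \cite{IMMS} then solved Problems 1 and 2 for step $2$, $k=1$ and all $p>1$, and bounded the lacunary $\rho$-variations for $\rho>\max(p,p')$. They identified the lack of a Weyl inequality as the obstacle in higher step; see also \cite{LMS}. To our knowledge, for general polynomial sequences all three problems have remained open in step $\ge3$, and Problem 3 has remained open for $p\ne2$ in step $2$. We solve the three problems in full.

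\begin{definition}\label{def}
A map $A:\Z^k\to\G$ is a polynomial map of degree at most $d$, where $d\ge1$, if $A(n)=g_1^{P_1(n)}\cdots g_t^{P_t(n)}$ for some $g_i\in\G$ and some polynomials $P_i:\Z^k\to\Z$ of degree at most $d$.
\end{definition}

The polynomial sequences of \cite{IMW}, defined there by iterated differences, are of this form \cite{Le}. A Calder\'on--Zygmund kernel is a $C^1$ function on $\R^k$ with
\begin{equation}\label{CZ}
(1+|t|)^k|K(t)|+(1+|t|)^{k+1}|\nabla K(t)|\le1,\qquad\sup_{R>0}\Big|\int_{|t|\le R}K(t)\,dt\Big|\le1 .
\end{equation}
For a sequence $a=(a_N)$ let $V^\rho(a)=\sup(\sum_i|a_{N_{i+1}}-a_{N_i}|^\rho)^{1/\rho}$, with the supremum over $N_1<N_2<\dots$. Let $\mathcal N_\lambda(a)$ be the supremum of the number of pairs $N_1<N_1'\le N_2<N_2'\le\dots$ with $|a_{N_i'}-a_{N_i}|\ge\lambda$. We fix $\rho\in(2,\infty)$ and, for a sequence of functions $F=(F_N)$, we write
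\[
\V_p(F)=\|V^\rho(F)\|_p+\sup_{\lambda>0}\|\lambda\,\mathcal N_\lambda(F)^{1/2}\|_p .
\]

\begin{theorem}\label{Main1}
Assume that $\G$ is nilpotent of step at most $\kappa$, $A:\Z^k\to\G$ is a polynomial map of degree at most $d$, $K$ satisfies \eqref{CZ}, $1<p<\infty$ and $f\in L^p(X)$.

(i) We have $\|\sup_N|H_Nf|\|_p\lesssim\|f\|_p$.

(ii) We have $\|\sup_N|M_Nf|\|_p+\V_p(M_Nf)\lesssim\|f\|_p$. In particular $M_Nf$ converges almost everywhere and in $L^p(X)$.

(iii) If $c_N=\sum_{|n|\le N}K(n)$ converges, then $H_Nf$ converges almost everywhere and in $L^p(X)$. If $\int_{1\le|t|\le R}K=0$ for all $R\ge1$, then $\V_p(H_Nf)\lesssim\|f\|_p$.

The implied constants depend only on $\kappa,d,k,p,\rho,\Omega$.
\end{theorem}

Part (ii) contains the linear case of the Furstenberg--Bergelson--Leibman conjecture \cite{BeLe}, \cite[Conjecture 1.1]{IMMS}; the multilinear case is not addressed here. Problems 1 and 2 have negative answers at $p=1$, even in the weak type sense, by Buczolich and Mauldin \cite{BuMa}. We prove the same for Problem 3.

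\begin{theorem}\label{End}
The operator $Hf(x)=\sum_{n\ne0}n^{-1}f(x_1-n,x_2-n^2)$ is not bounded from $\ell^1(\Z^2)$ to $\ell^{1,\infty}(\Z^2)$.
\end{theorem}

We outline the proof of Theorem \ref{Main1}. As in \cite{IMW}, we pass to a universal group, identified with $\Z^D$, and study the kernel $F$ of a high power $(TT^*)^r$ of a single-scale operator $T$. The method of \cite{IMW,IMMS} requires an arbitrarily large power saving for the exponential sum $\widehat F$ on the minor arcs. Our main observation is that the small saving given by the classical Weyl inequality is enough. We prove that $\|F\|_2\lesssim|B|^{-1/2}$, where $B$ is the ball supporting $F$, and that for any kernel with this property the norm of the \emph{non-commutative} convolution operator is controlled by a power of the supremum of its \emph{commutative} Fourier transform. Both facts are proved by descending the central series, a strategy proposed in \cite{IMMS}. Each step rests on an estimate for two unitary operators that commute up to a phase, which plays the role of quasirandomness in Gowers's argument \cite{Go}.

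It follows that $T$ is well approximated on $\ell^2$ by means of dyadic martingale differences, modulated by rational frequencies. These satisfy a Littlewood--Paley inequality on $\ell^p$ with a small loss. This is a martingale form of the Ionescu--Wainger theorem \cite{IW} for the canonical fractions \cite{KMPWW,KMSZ}. The use of that theorem as a Littlewood--Paley theory is due to Mirek \cite{Mi}, and our factorization through a product of finite groups is modeled on Tao's adelic approach \cite{Ta}. We conclude with the bootstrap argument of \cite{DuRu} and the decompositions of variations used in \cite{JSW,MSZ2}.

In section \ref{transf} we reduce Theorem \ref{Main1} to a statement on the universal group, Theorem \ref{Main2}. In section \ref{oper} we construct the Littlewood--Paley operators, and in section \ref{proof} we prove Theorem \ref{Main2}. Sections \ref{oscil} and \ref{orth} contain the two main tools; they are independent of sections \ref{oper} and \ref{proof}. Theorem \ref{End} is proved in section \ref{counter}.

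\section{A transference argument}\label{transf}

Let $\g=\g_1\oplus\dots\oplus\g_\kappa$ be the free nilpotent real Lie algebra of step $\kappa$ with generators $X_\alpha$, $\alpha\in\mathbb N^k$, $1\le|\alpha|\le\kappa d$. Take the generators as a basis of $\g_1$, and choose inductively a basis of $\g_l$ among the brackets of basis vectors of $\g_1$ and $\g_{l-1}$. The structure constants are rational. Dividing the basis of each $\g_l$ by $M_0^{l-1}$ multiplies all of them by $M_0$. We can therefore fix an integer $M_0\ge1$ such that, in the rescaled basis $Y_1,\dots,Y_D$, the Baker--Campbell--Hausdorff product on $\g=\R^D$ is given by polynomials with integer coefficients. Then $\G_0=\Z^D$ is a group, $x^{-1}=-x$, and reduction modulo any integer is a homomorphism. Let
\[
A_0(n)=\sum_\alpha n^\alpha X_\alpha\in\G_0,\qquad T[w]f(x)=\sum_{n\in\Z^k}w(n)f(A_0(n)^{-1}x).
\]

Give $X_\alpha$ the weight $|\alpha|$, let weights add under brackets, and let $d_i$ be the weight of $Y_i$. The dilations $\lambda\circ x=(\lambda^{d_i}x_i)_i$ are automorphisms of $\g$, and $\lambda\circ A_0(n)=A_0(\lambda n)$. Let
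\[
|x|_\circ=\max_i|x_i|^{1/d_i},\qquad B_N=\{x\in\G_0:|x|_\circ\le N\},\qquad\nu=d_1+\dots+d_D.
\]
Then $|xy|_\circ\lesssim|x|_\circ+|y|_\circ$, and $|B_N|\approx N^\nu$ for $N\ge1$.

We say that $w:\Z^k\to\mathbb C$ is \emph{adapted to} the integer $N\ge1$ if
\begin{equation}\label{adapt}
|w|\lesssim N^{-k}\one_{[-N,N]^k},\qquad\|w(\cdot+m)-w\|_1\lesssim|m|/N\quad\text{for all }m\in\Z^k .
\end{equation}
Constants in conclusions may depend on the implied constants in such hypotheses. If $w$ is adapted to $N$ and has sum zero, then averaging $w$ over translations by $[1,q]^k$ gives
\begin{equation}\label{cancel}
\Big|\sum_nw(n)a(n)\Big|\lesssim q/N\qquad\text{for every $q$-periodic $a$ with }|a|\le1 .
\end{equation}

\begin{theorem}\label{Main2}
Let $v_1,v_2,\ldots$ be finitely supported functions on $\Z^k$. Assume that, whenever $j\ge1$ and $2^{j-1}\le N<N'\le2^j$, the function $v_{N'}-v_N$ is adapted to $2^j$ and has sum zero, and that
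\begin{equation}\label{hyp}
\|v_{N+1}-v_N\|_1\lesssim2^{-j},\qquad\sum_{2^{j-1}\le N<2^j}|v_{N+1}-v_N|\lesssim2^{-jk}.
\end{equation}
Then $\V_p(T[v_N]f)\lesssim\|f\|_p$ for all $1<p<\infty$ and $f\in\ell^p(\G_0)$.
\end{theorem}

We will use four properties of variations. The first two follow from the definitions (for the second, write $\lambda>\sum_s\lambda/(2s^2)$):
\begin{equation}\label{V12}
\V_p(F)\le2\|V^2(F)\|_p,\qquad\V_p\Big(\sum_{s\ge1}F^s\Big)\le2\sum_{s\ge1}s^2\,\V_p(F^s).
\end{equation}
The third is the Rademacher--Menshov inequality (see \cite{MSZ2}),
\begin{equation}\label{RM}
V^2(a_0,\dots,a_{2^n})\le\sqrt2\sum_{m=0}^n\Big(\sum_{i=1}^{2^m}|a_{i2^{n-m}}-a_{(i-1)2^{n-m}}|^2\Big)^{1/2}.
\end{equation}
The fourth is L\'epingle's inequality, with its endpoint due to Pisier--Xu and Bourgain (see \cite{JSW,MSZ1}). If $\F_l$ are the conditional expectations of a monotone sequence of $\sigma$-finite $\sigma$-algebras, then
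\begin{equation}\label{Lep}
\V_p(\F_lf)\lesssim\|f\|_p,\qquad1<p<\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{Main1}, assuming Theorem \ref{Main2}]
We may replace $\G$ by the free nilpotent group of step $\kappa$ on $g_1,\dots,g_t$. By Malcev's theorem this is a subgroup of a simply connected nilpotent Lie group of step at most $\kappa$. Replacing $A(n)$ by $A(n)A(0)^{-1}$ and $f$ by a translate, we may assume $A(0)=1$. By the Baker--Campbell--Hausdorff formula, $\log A(n)=\sum_{1\le|\alpha|\le\kappa d}n^\alpha Z_\alpha$. The assignment $X_\alpha\mapsto Z_\alpha$ induces a morphism $\phi$ of Lie groups with $\phi(A_0(n))=A(n)$. So the subgroup $\G_1\subseteq\G_0$ generated by $A_0(\Z^k)$ acts on $X$ through $\phi$.

Theorem \ref{Main2} holds on $\ell^p(\G_1)$, by extending functions by zero. To transfer it to $X$, restrict to $N\le N_0$, and let $S$ be the finite set of the elements $A_0(n)^{-1}$ which occur. Since $\G_1$ is amenable, there is a finite nonempty $U\subseteq\G_1$ with $|SU|\le2|U|$. Let $f_x(g)=f(gx)\one_{SU}(g)$. Then $T[v_N]f(gx)=T[v_N]f_x(g)$ for $g\in U$. Apply the theorem to $f_x$, take $p$-th powers (with $\lambda$ fixed, in the case of jumps), integrate in $x$ and divide by $|U|$. Letting $N_0\to\infty$, we obtain the conclusion of Theorem \ref{Main2} on $L^p(X)$.

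We apply this with $v_N=\one_{\Omega_N}/|\Omega_N|$ and, taking for $\Omega$ the closed unit ball, with $v_N=(K-c_N/|\Omega_N|)\one_{\Omega_N}$. We have $|\Omega_N|=|\Omega|N^k+O(N^{k-1})$, $|c_N|\lesssim1$ and $|c_{N+1}-c_N|\lesssim1/N$. So in both cases
\[
|v_{N+1}-v_N|\lesssim N^{-k}\one_{\Omega_{N+1}\setminus\Omega_N}+N^{-k-1}\one_{\Omega_N},
\]
which gives \eqref{hyp}. The differences $v_{N'}-v_N$ have sum zero, and they satisfy \eqref{adapt} because a line meets a convex set in an interval. This proves (ii) and the bound $\V_p(H_Nf-c_NM_Nf)\lesssim\|f\|_p$. Together these give (i) and the first claim in (iii). Under the last hypothesis in (iii) we have $c_N=c_\infty+O(1/N)$. Thus $V^2((c_N-c_\infty)M_Nf)\lesssim\sup_N|M_Nf|$, and the last claim follows from \eqref{V12}.
\end{proof}

From now on $C$ and $\delta$ denote large and small positive constants depending only on $\kappa,d,k$. We write $e(t)=\exp(2\pi it)$, $e_\theta(x)=e(\theta\cdot x)$, and $\|\cdot\|$ for operator norms on Hilbert spaces. Convolution is defined by $F*f(x)=\sum_yF(xy^{-1})f(y)$, and $\|F\|_\op$ is the norm of $f\mapsto F*f$ on $\ell^2$.

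\section{The Littlewood--Paley operators: identities and estimates}\label{oper}

With the quasi-metric $|xy^{-1}|_\circ$ and counting measure, $\G_0$ is a space of homogeneous type. By Christ's theorem \cite[Theorem 11]{Ch} there are $\eta\in(0,1]$ and partitions $\Q_l$, $l\ge0$, of $\G_0$ into ``cubes'', such that $\Q_l$ refines $\Q_{l+1}$ and, for $I\in\Q_l$ and $g\in\G_0$,
\begin{equation}\label{cubes}
\sup_{x,y\in I}|xy^{-1}|_\circ\lesssim2^l,\qquad|\{x\in I:gx\notin I\}|\lesssim(2^{-l}|g|_\circ)^\eta|I| .
\end{equation}
Let $\E_l$ be the conditional expectation with respect to $\Q_l$. Applying \eqref{cubes} to $g$ and $g^{-1}$, we get
\begin{equation}\label{shift}
\|(\E_lf)(g\,\cdot)-\E_lf\|_2\lesssim(2^{-l}|g|_\circ)^{\eta/2}\|f\|_2 .
\end{equation}
Suppose that $u$ is $q$-periodic on $\Z^D$, with mean $\bar u$, and $|u|\le1$. For every $x$, the average of $u(gx)$ over $g\in[1,q]^D$ equals $\bar u$. Hence \eqref{cubes} also gives
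\begin{equation}\label{equi}
|\E_lu-\bar u|\lesssim q2^{-\eta l}.
\end{equation}

For $s\ge1$ let $\Sigma_s$ be the set of points of $\T^D$ of order at most $2^s$, so that $|\Sigma_s|\le2^{(D+1)s}$. Define the self-adjoint operators
\[
E^s_lf=\sum_{\theta\in\Sigma_s}e_\theta\,\E_l(e_{-\theta}f).
\]
Their norms on every $\ell^p$ are at most $2^{Cs}$. For distinct $\theta,\xi\in\Sigma_s$, \eqref{equi} shows that the operator $\E_le_{\xi-\theta}\E_{l'}=\E_l(\E_{\min(l,l')}e_{\xi-\theta})\E_{l'}$ has norm $\lesssim4^s2^{-\eta\min(l,l')}$. Therefore
\begin{align}
\|(1-E^s_l)(e_\xi\E_lf)\|_2&\lesssim2^{Cs-\eta l}\|f\|_2,&&\xi\in\Sigma_s,\label{rep1}\\
\|E^s_lE^{s'}_{l'}-E^{s'}_{\max(l,l')}\|&\lesssim2^{Cs-\eta\min(l,l')},&&s'\le s.\label{rep2}
\end{align}

Let $L$ be a large integer. The constants $C,\delta$ will not depend on $L$. For $l\ge Ls$, \eqref{rep2} gives $\|(E^s_l)^2-E^s_l\|\le1$, so $\|E^s_l\|\le2$. For $j,s\ge1$ we define
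\[
\Delta_{j,0}=0,\qquad\Delta_{j,s}=\begin{cases}E^s_{j-Ls}-E^s_{j+Ls}&\text{if }j\ge2Ls,\\ 1&\text{if }j<2Ls.\end{cases}
\]
Expanding the product and using \eqref{rep2}, we obtain
\begin{equation}\label{rep3}
\|\Delta_{j,s}\Delta_{j,s'}-\Delta_{j,s'}\|\lesssim2^{Cs-\eta j/2}\,\one_{\{j\ge2Ls\}},\qquad s'\in\{s-1,s\}.
\end{equation}

\begin{proposition}\label{LP}
If $1<p<\infty$, $\eps>0$ and $L\ge L(p,\eps)$, then
\[
\Big\|\Big(\sum_j|\Delta_{j,s}f|^2\Big)^{1/2}\Big\|_p\lesssim_{p,\eps,L}2^{\eps s}\|f\|_p,\qquad s\ge1 .
\]
\end{proposition}

\begin{proof}
Let $R=2^s$, and let $\Y=(\Z/R!\,\Z)^D$ carry the uniform probability measure. Define
\[
Wf(x,y)=\sum_{\theta\in\Sigma_s}e_\theta(y)\,\E_{Ls}(e_{-\theta}f)(x),\qquad(x,y)\in\G_0\times\Y .
\]
By orthogonality of characters, $E^s_l=W^*\E_lW$ for $l\ge Ls$, where $\E_l$ acts in $x$. If $L$ is large, \eqref{equi} shows that Lemma \ref{IWlem} applies to each cube of $\Q_{Ls}$, with the exponents $p$ and $p'$ and with $\eps/4$. So $W$ has norm $\lesssim2^{\eps s/4}$ from $\ell^p$ to $L^p$ and from $\ell^{p'}$ to $L^{p'}$.

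Any finite sum $\sum_{j\ge2Ls}\pm(\E_{j-Ls}-\E_{j+Ls})$ is a martingale transform with coefficients bounded by $2Ls$. By Burkholder's inequality its norm on $L^p$ is $O(Ls)$. Hence $\|\sum_j\pm\Delta_{j,s}f\|_p\lesssim Ls2^{\eps s/2}\|f\|_p$, and Khintchine's inequality completes the proof.
\end{proof}

\begin{proposition}\label{approx}
If $L$ is sufficiently large and $w$ is adapted to $2^j$ and has sum zero, then
\[
\|(1-\Delta_{j,s})T[w]\|+\|T[w](1-\Delta_{j,s})\|\lesssim2^{-\delta s},\qquad s\ge0 .
\]
\end{proposition}

\begin{proof}
We may assume $s\ge1$ and $j\ge2Ls$. Let $N=2^j$, $R=2^s$, and let $T$ be $T[w]$ or $T[w]^*$. It suffices to prove
\begin{equation}\label{two}
\|TE^s_{j+Ls}\|\lesssim2^{-s},\qquad\|(1-E^s_{j-Ls})T\|\lesssim2^{-\delta s}.
\end{equation}
Let $\theta\in\Sigma_s$ and $u=\E_{j+Ls}(e_{-\theta}f)$. By \eqref{shift}, $\|T(e_\theta u)-uTe_\theta\|_2\lesssim2^{-\eta Ls/2}\|f\|_2$. The function $n\mapsto e_\theta(A_0(n)^{\pm1}x)$ has a period at most $R$, so $|Te_\theta|\lesssim R/N$ by \eqref{cancel}. Summing over $\theta$ gives the first bound in \eqref{two}.

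For the second bound let $l=j-Ls\ge Ls$ and $E=E^s_l$. We use Proposition \ref{minor} and its notation. If $h_N(\theta)\le R$, then $\theta=a/q+\beta$ with $q\le R$ and $|\beta_i|\le RN^{-d_i}$. Let $\psi=\chi_Ne_\beta$. Expanding $e_{a/q}(xy^{-1})$ in a finite Fourier series in $x$, we get
\[
(\chi_Ne_\theta)*f=\sum_{q\xi=0}e_\xi\cdot\big(\psi*(c_\xi f)\big),\qquad|c_\xi(y)|\le1 .
\]
By rescaling, $|\psi(gx)-\psi(x)|\lesssim R2^{l-j}\one_{B_{CN}}(x)$ when $|g|_\circ\lesssim2^l$. Therefore $\|(1-\E_l)(\psi*u)\|_2\lesssim R2^{-Ls}N^\nu\|u\|_2$ for all $u$. With \eqref{rep1}, this gives
\[
\|(1-E)((\chi_Ne_\theta)*f)\|_2\lesssim2^{Cs-\eta Ls}N^\nu\|f\|_2 .
\]
We integrate in $\theta$, using \eqref{meas} and $|\widehat F|\lesssim1$, and obtain $\|(1-E)(F_R*f)\|_2\lesssim2^{-s}\|f\|_2$ for large $L$. By Proposition \ref{minor}, $\|(1-E)(TT^*)^r\|\lesssim2^{-\delta s}$. Finally, let $\|u\|_2=1$ and $v=(1-E)u$. H\"older's inequality for the spectral measure of $TT^*$ gives
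\[
\|T^*v\|_2^{2r}\lesssim\langle(TT^*)^rv,v\rangle\lesssim\|(1-E)(TT^*)^r\| .
\]
This proves \eqref{two}, with a smaller $\delta$.
\end{proof}

\section{Proof of Theorem \ref{Main2}}\label{proof}

For $j\ge0$ let $\M_j=T[w]$, where $w$ is the uniform probability measure on $[-2^j,2^j]^k\cap\Z^k$. We call $p_0\in(1,\infty)$ \emph{admissible} if
\begin{equation}\label{vec}
\Big\|\Big(\sum_j|\M_jf_j|^2\Big)^{1/2}\Big\|_{p_0}\lesssim\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_{p_0}.
\end{equation}
Clearly $2$ is admissible. In the next two lemmas we assume that
\begin{equation}\label{pass}
1/p=\vartheta/2+(1-\vartheta)/p_0\quad\text{for some admissible $p_0$ and some }\vartheta\in(0,1].
\end{equation}
Afterwards we show that every $p\in(1,\infty)$ has this form. We decompose
\[
T[w]=\sum_{s\ge1}S_{j,s}[w],\qquad S_{j,s}[w]=\Delta_{j,s}T[w]\Delta_{j,s}-\Delta_{j,s-1}T[w]\Delta_{j,s-1}.
\]
For each $j$ this is a finite sum.

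\begin{lemma}\label{key}
Assume \eqref{pass}, and fix $L$ sufficiently large. Let $m\ge0$, and let $w_{j,i}$, $j\ge1$, $1\le i\le2^m$, be adapted to $2^j$, have sum zero and vanish for large $j$. Assume that $\|w_{j,i}\|_1\lesssim2^{-m}$ and $\sum_i|w_{j,i}|\lesssim2^{-jk}$. Then, with $\delta'=\delta'(\vartheta)>0$,
\begin{equation}\label{keyb}
\Big\|\Big(\sum_i\Big|\sum_jS_{j,s}[w_{j,i}]f\Big|^2\Big)^{1/2}\Big\|_p\lesssim2^{-\delta'(s+m)}\|f\|_p .
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta\le1$ be as in Proposition \ref{approx} and let $\eps=\vartheta\delta/16$. We take $L$ so large that Proposition \ref{LP} holds for the exponents $2,p_0,p_0'$.

Write $S_{j,i}=S_{j,s}[w_{j,i}]$. By Proposition \ref{approx} and \eqref{rep3},
\[
\|S_{j,i}\|\lesssim\min(2^{-m},2^{-\delta s})\le2^{-3m/4-\delta s/4},\qquad\sum_j\|S_{j,i}-\Delta_{j,s}S_{j,i}\Delta_{j,s}\|\lesssim2^{-m-s}.
\]
The Cauchy--Schwarz inequality and Proposition \ref{LP} give $\|\sum_jS_{j,i}\|\lesssim2^{2\eps s-3m/4-\delta s/4}$. Summing the squares over $i$, we get \eqref{keyb} on $\ell^2$ with the constant $2^{2\eps s-(m+\delta s)/4}$.

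For any choice of signs, the operators $T_j=\sum_i\pm T[w_{j,i}]$ satisfy $|T_jf|\lesssim\M_j|f|$. For $s'\in\{s-1,s\}$, \eqref{vec} and Proposition \ref{LP} therefore give
\[
\Big|\sum_j\langle T_j\Delta_{j,s'}f,\Delta_{j,s'}g\rangle\Big|\lesssim2^{2\eps s}\|f\|_{p_0}\|g\|_{p_0'} .
\]
By Khintchine's inequality, \eqref{keyb} holds on $\ell^{p_0}$ with the constant $2^{2\eps s}$. Interpolation gives the lemma with $\delta'=\vartheta\delta/8$.
\end{proof}

\begin{lemma}\label{long}
Assume \eqref{pass}. If $w_j$ is adapted to $2^j$ and has sum zero for every $j\ge1$, then
\[
\V_p\Big(\sum_{1\le j\le J}T[w_j]f:J\ge0\Big)\lesssim\|f\|_p .
\]
\end{lemma}

\begin{proof}
We may assume that $w_j=0$ for large $j$ and that $\|f\|_p=1$. Fix $s\ge1$ and let $f_j=S_{j,s}[w_j]f$. By Lemma \ref{key} with $m=0$,
\begin{equation}\label{signs}
\Big\|\sum_j\sigma_jf_j\Big\|_p\lesssim2^{-\delta's}\qquad\text{whenever }|\sigma_j|\le1 .
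\end{equation}
By \eqref{V12} it suffices to prove $\V_p(\sum_{j\le J}f_j)\lesssim s^32^{-\delta's}$, and we may treat the ranges $j\le L4^s$ and $j>L4^s$ separately. In the first range \eqref{RM} produces $O(s)$ square functions, and each of them is controlled by \eqref{signs} and Khintchine's inequality.

Let now $j>L4^s$ and $Q=(2^s)!\le2^{4^s}$. Let $\F_l$ be the conditional expectation for the partition generated by $\Q_l$ and the residue classes modulo $Q$. Then $\F_{j-Ls}f_j=f_j$. By \eqref{equi}, each residue class occupies a proportion $Q^{-D}(1+O(\tau_j))$ of each cube of $\Q_{j-Ls}$, where $\tau_j=Q^{D+1}2^{-\eta j/2}$ is small. Thus
\[
|\F_{j+Ls}u-\E_{j+Ls}u|\lesssim\tau_j\,\E_{j+Ls}|u|\qquad\text{if }u=\E_{j-Ls}u .
\]
The function $f_j$ is a sum of at most $2|\Sigma_s|$ terms $e_\theta u$, where $Q\theta=0$, $u=\E_{j-Ls}u$, $\E_{j+Ls}u=0$ and $\|u\|_p\lesssim2^{Cs}$. Multiplication by $e_\theta$ commutes with $\F_l$. So, for large $L$,
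\begin{equation}\label{err}
\sum_{j>L4^s}\|\F_{j+Ls}f_j\|_p\lesssim2^{Cs}\sum_{j>L4^s}\tau_j\lesssim2^{-s}.
\end{equation}
We may therefore replace $f_j$ by $f_j'=(\F_{j-Ls}-\F_{j+Ls})f_j$. Restrict $j$ and $J$ to one residue class modulo $2Ls$, and let $g=\sum_jf_j'$. Then $\sum_{j\ge J}f_j'=\F_{J-Ls}g$, and $\|g\|_p\lesssim2^{-\delta's}$ by \eqref{signs} and \eqref{err}. We apply \eqref{Lep} to $g$ and add the $2Ls$ classes using \eqref{V12}.
\end{proof}

We now remove the assumption \eqref{pass}. Lemma \ref{long}, applied to the differences $\M_j-\M_{j-1}$, shows that $f\mapsto\sup_j|\M_jf|$ is bounded on $\ell^p$ whenever $p$ satisfies \eqref{pass}. By positivity, $(f_j)\mapsto(\M_jf_j)$ is then bounded on $\ell^p(\ell^\infty)$. It is also bounded on $\ell^1(\ell^1)$, so by interpolation the exponent $p_0$ with $p_0'=2p'$ is admissible. Starting from $p=2$ and iterating, we find admissible exponents arbitrarily close to $1$. The automorphism of $\G_0$ acting by $(-1)^l$ on $\g_l$ conjugates $\M_j$ to $\M_j^*$, so the duals of admissible exponents are admissible. Hence every $p\in(1,\infty)$ satisfies \eqref{pass}.

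Finally, let $F_N=T[v_N]f$, and let $N_*$ be the largest power of $2$ not exceeding $N$. Lemma \ref{long} gives $\V_p(F_{N_*})\lesssim\|f\|_p$. The sequence $F_N-F_{N_*}$ vanishes at the powers of $2$, so by \eqref{RM}
\[
V^2(F_N-F_{N_*})\lesssim\Big(\sum_jV^2(F_N:2^{j-1}\le N\le2^j)^2\Big)^{1/2}\lesssim\sum_{m\ge0}\Big(\sum_{j>m}\sum_{i=1}^{2^m}|T[w^m_{j,i}]f|^2\Big)^{1/2}.
\]
Here $w^m_{j,i}$ is the increment of $v_N$ over the $i$-th of the $2^m$ equal subintervals of $[2^{j-1},2^j]$. By \eqref{hyp}, Lemma \ref{key} applies to $\sigma_jw^m_{j,i}$ for any finitely supported sequence $\sigma_j\in\{0,\pm1\}$. Summing over $s$ and averaging over the signs, we see that the $m$-th term has norm $\lesssim2^{-\delta'm}\|f\|_p$. In view of \eqref{V12}, this proves Theorem \ref{Main2}.

\section{Estimates on exponential sums and convolution operators}\label{oscil}

For an integer $N\ge1$ and a point $\theta$ of a torus whose coordinates carry weights $d_i$, define the \emph{height}
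\[
h_N(\theta)=\min_{q\in\Z,\,q\ge1}\Big(q+\sum_iN^{d_i}\operatorname{dist}(q\theta_i,\Z)\Big).
\]
Then $1\le h_N\lesssim N^C$, $h_{CN}\approx h_N$ and $h_N(\theta)\lesssim\prod_ih_N(\theta_i)$. On $\T^D$ we have
\begin{equation}\label{meas}
|\{h_N\le R\}|\lesssim R^{D+1}N^{-\nu},\qquad\text{hence}\qquad\int h_N^{-D-2}\,d\theta\lesssim N^{-\nu},
\end{equation}
and similarly for any subset of the coordinates. We write $\widehat F(\theta)=\sum_xF(x)e(-\theta\cdot x)$.

\begin{proposition}\label{minor}
There are an integer $r\ge1$ and a function $\chi\in C_c^\infty(\R^D)$ with the following property. Let $w$ be adapted to $N$, let $T$ be $T[w]$ or $T[w]^*$, and let $F$ be the convolution kernel of $(TT^*)^r$. For $R\ge1$ let
\[
F_R=\chi_N\int_{\{h_N\le R\}}\widehat F(\theta)e_\theta\,d\theta,\qquad\chi_N(x)=\chi(N^{-1}\circ x).
\]
Then $\|F-F_R\|_\op\lesssim R^{-\delta}$.
\end{proposition}

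We use the classical Weyl inequality in the following form (the case of equal sides in \cite[Erratum, Proposition 2.2]{GT}). Let $P(n)=\sum_\alpha\xi_\alpha n^\alpha$ be a real polynomial on $\Z^m$, and let $\xi=(\xi_\alpha)_{\alpha\ne0}$, with weights $|\alpha|$. If $|\sum_{n\in[1,N]^m}e(P(n))|\ge\tau N^m$, then $h_N(\xi)\lesssim\tau^{-C}$. Here, and in the next lemma, the constants depend on $m$ and $\deg P$.

\begin{lemma}\label{Weyl}
If $w:\Z^m\to\mathbb C$ is adapted to $N$, then $|\sum_nw(n)e(P(n))|\lesssim h_N(\xi)^{-\delta}$.
\end{lemma}

\begin{proof}
Let $\tau$ be the left-hand side. Since $h_N\lesssim N^C$, we may assume that $N$ is large and $\tau\ge N^{-1/2}$. Let $N'=\lfloor c\tau N\rfloor$, with $c>0$ small. Averaging $w$ over translations by $[1,N']^m$ changes the sum by at most $\tau/2$. So for some $n_0\in[-N,N]^m$ the average of $e(P(n_0+n))$ over $[1,N']^m$ has modulus $\gtrsim\tau$. The coefficients $\xi'$ of $P(n_0+\cdot)$ therefore satisfy $h_N(\xi')\lesssim\tau^{-C}$. Since $\xi_\alpha=\sum_{\beta\ge\alpha}\binom\beta\alpha(-n_0)^{\beta-\alpha}\xi'_\beta$, we have $h_N(\xi)\lesssim h_N(\xi')$.
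\end{proof}

Assume for the moment that $\kappa\ge2$. The quotient $\G_0'=\G_0/(\G_0\cap\g_\kappa)$ is the group constructed from the same generators in step $\kappa-1$. We denote its balls by $B_N'$, with $|B'_N|\approx N^{\nu'}$. Separating the coordinates in $\g_\kappa$, the product in $\G_0$ is
\[
(x,z)(y,z')=(xy,z+z'+b(x,y)),\qquad x,y\in\G_0',
\]
where each $b_i$ has integer coefficients and is homogeneous of degree $d_i$ under the dilations. Let $F_\zeta(x)=\sum_zF(x,z)e(-\zeta\cdot z)$. The formula $\pi_\zeta(x,z)\one_{\{y\}}=e(-\zeta\cdot(z+b(x,y)))\one_{\{xy\}}$ defines a unitary representation of $\G_0$ on $\ell^2(\G_0')$, and
\begin{equation}\label{fibre}
(F*f)_\zeta=\pi_\zeta(F)f_\zeta,\qquad\text{where}\quad\pi_\zeta(F)=\sum_{x\in\G_0'}F_\zeta(x)\pi_\zeta(x,0).
\end{equation}

\begin{lemma}\label{twist}
If $F$ is supported in $B_N$, then $\|\pi_\zeta(F)\|\lesssim h_N(\zeta)^{-\delta}N^{\nu'/2}\|F_\zeta\|_2$.
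\end{lemma}

\begin{proof}
Choose $Y_i\in\g_\kappa$ with $h_N(\zeta_i)\gtrsim h_N(\zeta)^{1/D}$. By construction $M_0Y_i=[Y_a,Y_{a'}]$ for some $a,a'$, and this element is central. So the unitary operators $U=\pi_\zeta(Y_a)$ and $V=\pi_\zeta(Y_{a'})$ satisfy $UV=e(\alpha)VU$, where $\alpha=-M_0\zeta_i$. Let $N_1=N^{d_a}$ and $N_2=N^{d_{a'}}$, so $N_1N_2=N^{d_i}$. Let $h=h_N(\alpha)$, with the weight $d_i$; then $h\ge h_N(\zeta_i)/M_0$. We claim that, for unit vectors $u,v$,
\begin{equation}\label{UV}
\frac1{N_1N_2}\sum_{m=1}^{N_1}\sum_{n=1}^{N_2}|\langle U^mV^nu,v\rangle|^2\lesssim N^{-1}+h^{-1}.
\end{equation}

Partition $\T$ into $N_2$ equal arcs $J$. For a complex measure $\mu$ on $\T$, majorizing by Fej\'er weights gives
\[
\frac1{N_2}\sum_{n=1}^{N_2}\Big|\int e(nt)\,d\mu\Big|^2\lesssim\iint\frac{d|\mu|(t)\,d|\mu|(t')}{(1+N_2\operatorname{dist}(t-t',\Z))^2}\lesssim\sum_J|\mu|(J)^2 .
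\]
The spectral measures of $V$ satisfy $|\mu_{u,v'}|(J)^2\le\mu_u(J)\mu_{v'}(J)$. For $v'=U^{-m}v$ we have $\langle V^nv',v'\rangle=e(mn\alpha)\langle V^nv,v\rangle$, so $\mu_{v'}(J)=\mu_v(J-m\alpha)$. Since $\mu_u$ and $\mu_v$ are probability measures, the left-hand side of \eqref{UV} is
\[
\lesssim\sum_J\mu_u(J)\frac1{N_1}\sum_m\mu_v(J-m\alpha)\le\sup_{J,t}\frac{|\{1\le m\le N_1:t+m\alpha\in J\}|}{N_1}.
\]
By Dirichlet's lemma there are coprime integers $a_0,q$ with $1\le q\le2N_1N_2/h$ and $|q\alpha-a_0|\le h/(2N_1N_2)$. The definition of $h$ forces $q\ge h/2$. The points $m\alpha$, $m'\alpha$ are $1/(2q)$-separated if $0<|m-m'|\le q/2$. Hence the last supremum is $\lesssim N_1^{-1}(1+N_1/q)(1+q/N_2)\lesssim N^{-1}+h^{-1}$. This proves \eqref{UV}.

For all $m,n$ as in \eqref{UV} we have $B_N'\subseteq Y_a^mY_{a'}^nB'_{CN}$ in $\G_0'$. Applying \eqref{UV} to the vectors $\pi_\zeta(y,0)u$, $y\in B'_{CN}$, we obtain
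\[
\sum_{x\in B'_N}|\langle\pi_\zeta(x,0)u,v\rangle|^2\lesssim N^{\nu'}(N^{-1}+h^{-1})\lesssim N^{\nu'}h_N(\zeta)^{-2\delta}.
\]
The lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{mean}
Let $\sigma$ be the distribution of $A_0(n)^{\pm1}$, where $n\in[-N,N]^k\cap\Z^k$ and the sign are chosen uniformly. Then $\|\sigma^{*r}\|_2^2\lesssim N^{-\nu}$ for all $r\ge r_0(\kappa,d,k)$.
\end{lemma}

\begin{proof}
The norm does not increase with $r$, so it suffices to find one $r$. We use induction on the step, with the generators fixed. In step $1$ we have $|\widehat\sigma|\lesssim h_N^{-\delta}$ by Lemma \ref{Weyl}, and the claim follows from Plancherel's theorem and \eqref{meas}.

In higher step, let $r'$ be the exponent for $\G_0'$ and let $F=\sigma^{*r'}$. Then $|F_\zeta|\le F_0$, and $\|F_0\|_2\lesssim N^{-\nu'/2}$ by the induction hypothesis. So $\|\pi_\zeta(F)\|\lesssim h_N(\zeta)^{-\delta}$ by Lemma \ref{twist}. For a large fixed $m$, \eqref{fibre} and \eqref{meas} give
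\[
\|F^{*(m+1)}\|_2^2=\int\|\pi_\zeta(F)^mF_\zeta\|_2^2\,d\zeta\lesssim N^{-\nu'}\int h_N(\zeta)^{-2m\delta}\,d\zeta\lesssim N^{-\nu'}N^{-(\nu-\nu')}.\qedhere
\]
\end{proof}

\begin{lemma}\label{inverse}
If $F$ is supported in $B_N$ and $\|F\|_2\lesssim N^{-\nu/2}$, then $\|F\|_\op\lesssim\|\widehat F\|_\infty^\delta$.
\end{lemma}

\begin{proof}
In step $1$ this follows from Plancherel's theorem. Assume the lemma for $\G_0'$, with the exponent $\delta_1$. By \eqref{fibre} it suffices to bound $\|\pi_\zeta(F)\|$ for each $\zeta$. Let $h=h_N(\zeta)$. The Cauchy--Schwarz inequality gives $\|F_\zeta\|_2\lesssim N^{-\nu'/2}$, so $\|\pi_\zeta(F)\|\lesssim h^{-\delta}$ by Lemma \ref{twist}. We will show that also
\begin{equation}\label{untw}
\|\pi_\zeta(F)\|\lesssim h^C\|\widehat F\|_\infty^{\delta_1}.
\end{equation}
A weighted geometric mean of the two bounds eliminates $h$ and proves the lemma.

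The right translations of $\G_0$ induce unitary operators on $\ell^2(\G_0')$ which commute with $\pi_\zeta(F)$ and translate supports on the right. Also, $\pi_\zeta(F)$ enlarges supports by at most $N$ in the quasi-metric. By a covering with bounded overlap, it suffices to estimate $\pi_\zeta(F)f$ for $f$ supported in $B'_{CN}$.

Write $\zeta=a/q+\beta$ with $q\le h$ and $|\beta_i|\le hN^{-d_i}$. The function $e(-a\cdot b(x,y)/q)$ is $q$-periodic. By homogeneity, $e(-\beta\cdot b(x,y))$ is a smooth function of $(N^{-1}\circ x,N^{-1}\circ y)$, whose derivatives of order $n$ are $O_n(h^n)$ on bounded sets. Applying Fourier inversion to both factors, after a smooth cutoff in the second, we get
\[
e(-\zeta\cdot b(x,y))=\int e_\xi(x)e_{\xi'}(y)\,d\mu(\xi,\xi'),\qquad x,y\in B'_{CN},
\]
where the measure $\mu$ has total variation $\lesssim h^C$. Therefore
\[
\pi_\zeta(F)f=\int(e_\xi F_\zeta)*(e_{\xi'}f)\,d\mu(\xi,\xi'),
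\]
with ordinary convolution on $\G_0'$. The Fourier transform of $e_\xi F_\zeta$ is $\widehat F(\cdot-\xi,\zeta)$. So \eqref{untw} follows from the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minor}]
We treat $T=T[w]$; for the adjoint, replace $A_0$ by $A_0^{-1}$ and $w$ by $\overline w$. The kernel $F$ is the push-forward of a function on $\Z^{2rk}$, adapted to $N$, under the map
\[
\Phi(n_1,\dots,n_{2r})=A_0(n_1)A_0(n_2)^{-1}\cdots A_0(n_{2r-1})A_0(n_{2r})^{-1}.
\]
Each coordinate $\Phi_i$ is a homogeneous polynomial of degree $d_i$ with integer coefficients.

The vectors $A_0(n)$ span $\g_1$. An iterated group commutator of $l$ of them equals the corresponding Lie bracket modulo $\g_{l+1}\oplus\dots\oplus\g_\kappa$. So finitely many words in the $A_0(n)^{\pm1}$ span $\g$. Since $A_0(0)$ is the identity, these words are values of $\Phi$ when $r$ is large. We fix such an $r\ge r_0$. Then $\Phi_1,\dots,\Phi_D$ are linearly independent. Consequently a fixed positive integer multiple of each $\theta_i$ is a fixed integer combination of the coefficients of degree $d_i$ of the polynomial $\theta\cdot\Phi$. The height of the coefficients of this polynomial is thus $\gtrsim h_N(\theta)$, and Lemma \ref{Weyl} gives
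\[
|\widehat F(\theta)|\lesssim h_N(\theta)^{-\delta}.
\]
Moreover $|F|\lesssim\sigma^{*2r}$, so $\|F\|_2\lesssim N^{-\nu/2}$ by Lemma \ref{mean}.

Choose $0\le\chi\le1$, independent of $N$, such that $\chi_N=1$ on the support of $\sigma^{*2r}$. Then $F-F_R=\chi_N\int_{\{h_N>R\}}\widehat F(\theta)e_\theta\,d\theta$. This kernel is supported in $B_{CN}$ and its $\ell^2$ norm is at most $\|F\|_2$. Its Fourier transform is $O(R^{-\delta})$, because $\chi_N$ is a superposition of characters of total mass $\|\widehat\chi\|_{L^1(\R^D)}$. Lemma \ref{inverse} completes the proof.
\end{proof}

\section{An orthogonality lemma for rational frequencies}\label{orth}

The following lemma is a finite version of the Ionescu--Wainger theorem for canonical fractions \cite{KMPWW}, on an arbitrary well-distributed set. We give a direct proof. Finite sets carry uniform probability measures, and $\E_I$ denotes the average over $I$.

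\begin{lemma}\label{IWlem}
For $1<p<\infty$ and $\eps>0$ there is $C_1=C_1(p,\eps,D)$ with the following property. Let $R\ge2$ be an integer, $\Y=(\Z/R!\,\Z)^D$, and let $\Sigma$ be the set of points of $\T^D$ of order at most $R$. Let $I\subseteq\Z^D$ be finite, and assume that $|\E_Ie_\theta|\le R^{-C_1}$ for every nontrivial character $e_\theta$ of $\Y$ of order at most $R^{C_1}$. Then the operator
\[
Uf=\sum_{\theta\in\Sigma}\E_I(fe_{-\theta})\,e_\theta
\]
satisfies $\|Uf\|_{L^p(\Y)}\lesssim_{p,\eps}R^\eps\|f\|_{L^p(I)}$.
\end{lemma}

\begin{proof}
Let $r\ge2$ be an integer with $2r\ge\max(p,p',2(D+1)/\eps)$, and let $C_1=2r(D+1)$. We write $a\lessapprox b$ if $a\lesssim_{r,\eps'}R^{\eps'}b$ for every $\eps'>0$. Recall that $|\Sigma|\le R^{D+1}$.

{\bf Step 1.} For $1\le b\le R$ and $y\in\Y$, consider the weight
\[
\omega_{b,y}(x)=b^D\one_{\{x\equiv y\ (\mathrm{mod}\ b)\}}=\sum_{b\xi=0}e_\xi(x-y).
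\]
By hypothesis $\E_I(\omega_{b,y}e_{\theta-\theta'})$ differs from $\one_{\{\theta=\theta'\}}$ by at most $R^{D-C_1}$, if $\theta,\theta'\in\Sigma$ have orders coprime to $b$. So the Gram matrix of these characters has norm at most $2$, and
\begin{equation}\label{Bessel}
\sum_{\theta\in\Sigma,\ (\operatorname{ord}\theta,b)=1}|\E_I(\omega_{b,y}fe_{-\theta})|^2\le2\E_I(\omega_{b,y}|f|^2)\le4\|f\|_\infty^2 .
\end{equation}
The case $b=1$ shows that $\|U\|_{L^2\to L^2}\le2$.

Assume now $|f|\le1$. The group $\Y$ is the product of its $\pr$-primary parts $\Y_\pr$, $\pr\le R$ prime. For squarefree $m$ let $\Y_m=\prod_{\pr\mid m}\Y_\pr$. Let $u_m$ be the part of $Uf$ coming from those $\theta$ whose order has the same prime divisors as $m$. Then $u_m$ is a function on $\Y_m$, it has mean zero in each factor, and it vanishes if $m>R$. We claim that, for every $m$ and every $y\in\Y_m$,
\begin{equation}\label{cond}
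\sum_{m':\,(m',m)=1}\E_{y'\in\Y_{m'}}|u_{mm'}(y,y')|^2\lessapprox1 .
\end{equation}
By Plancherel's theorem in $y'$ and M\"obius inversion, the left-hand side equals
\[
\sum_{\theta\in\Sigma,\ (\operatorname{ord}\theta,m)=1}\Big|\sum_{q\le R/\operatorname{ord}\theta}\ \sum_{b\mid q}\mu(q/b)\,\E_I(\omega_{b,y}fe_{-\theta})\Big|^2,
\]
where $q$ runs over the integers with the same prime divisors as $m$. The number of such $q\le R$ is at most $R^{\eps'}\prod_{\pr\mid m}(\pr^{\eps'}-1)^{-1}\lesssim R^{\eps'}$, and each has $\lessapprox1$ divisors. So \eqref{cond} follows from \eqref{Bessel} and Minkowski's inequality.

{\bf Step 2.} We show that
\begin{equation}\label{mom}
\|Uf\|_{L^{2r}(\Y)}\lessapprox1 .
\end{equation}
Expand $\E_\Y|\sum_mu_m|^{2r}$. The term indexed by $(m_1,\dots,m_{2r})$ vanishes if some prime divides exactly one $m_i$. Otherwise we can write, uniquely, $m_i=\prod_{S\ni i}n_S$, where $S$ runs over the subsets of $\{1,\dots,2r\}$ with $|S|\ge2$ and the $n_S$ are pairwise coprime.

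Let $\mathcal Z$ be the disjoint union of the probability spaces $\Y_n$, $n\le R$ squarefree, and introduce variables $z_S=(n_S,y_S)\in\mathcal Z$. Define $\Phi_i((z_S)_{S\ni i})=|u_{m_i}((y_S)_{S\ni i})|$ if the $n_S$ with $S\ni i$ are pairwise coprime, and $\Phi_i=0$ otherwise. Then
\begin{equation}\label{prodint}
\E_\Y|Uf|^{2r}\le\int\prod_{i=1}^{2r}\Phi_i\ \prod_Sdz_S .
\end{equation}

Say that $\Phi\ge0$ has property $(P_t)$ if the integral of $\Phi^t$ in any subset of its variables is at most $1$, for all values of the other variables. The empty subset is allowed, so $(P_t)$ includes $\Phi\le1$ and implies $(P_{t'})$ for $t'\ge t$. Also, $(P_t)$ is preserved when $\Phi$ is replaced by its $L^t$ norm in one variable. By \eqref{cond} and the divisor bound, each $\Phi_i$ has $(P_2)$ after division by a constant $\lessapprox1$.

We now integrate out the variables $z_S$ in order of increasing $|S|$. The variable $z_S$ occurs in exactly $t=|S|$ factors, and by H\"older's inequality we may replace these by their $L^t$ norms in $z_S$. After this step all the factors have $(P_t)$. At the end they are constants at most $1$. So \eqref{prodint} gives \eqref{mom}.

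{\bf Step 3.} Let $g$ be a function on $\Y$ with $|g|\le1$. Then $U^*g$ is the restriction to $I$ of $G=\sum_{\theta\in\Sigma}\E_\Y(ge_{-\theta})e_\theta$. Expanding $|G|^{2r}$ and using the hypothesis,
\[
\E_I|G|^{2r}\le\E_\Y|G|^{2r}+|\Sigma|^{2r}R^{-C_1}\lessapprox1,
\]
where we applied \eqref{mom} with a complete set of residues in place of $I$. Thus $U$ and $U^*$ have norms $\lessapprox1$ from $L^\infty$ to $L^{2r}$. Their norms from $L^1$ to $L^\infty$ are at most $R^{D+1}$. By interpolation, their norms on $L^{2r+1}$ are $\lessapprox R^{(D+1)/(2r+1)}\le R^{\eps/2}$. The lemma follows by interpolation with the $L^2$ bound and duality.
\end{proof}

\section{A counterexample at the endpoint}\label{counter}

In this section we prove Theorem \ref{End}. Two devices are adapted from the counterexamples for maximal functions of Buczolich--Mauldin \cite{BuMa} and LaVictoire \cite{La}: rearranging a periodic function with a large prime period, and placing mass where only a small set sees it.

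Let $A(n)=(n,n^2)$. We regard periodic functions on $\Z^2$ as random variables, so $\E$, $\PP$ and $\|\cdot\|_2$ refer to the average over a period. Functions with pairwise coprime periods are independent. For $\alpha\in\mathbb Q/\Z$ and periodic $f$ let
\[
H_\alpha f(x)=\lim_{N\to\infty}\sum_{0<|n|\le N}\frac{e(\alpha n)}nf(x-A(n)),\qquad H=H_0,
\]
and let $G_\alpha f(x)$ be the mean of the periodic sequence $n\mapsto e(\alpha n)f(x-A(n))$. Expanding this sequence as a finite sum $\sum_\beta c_\beta(x)e(\beta n)$, we get, for every periodic $h$,
\begin{equation}\label{expand}
H_\alpha(fh)=G_\alpha f\cdot Hh+\sum_{\beta\ne0}c_\beta\,H_\beta h .
\end{equation}
A sequence of periodic functions $h_i$ is \emph{slow} if it is bounded in $L^2$ and $\|h_i(\cdot+y)-h_i\|_2\to0$ for each $y\in\Z^2$.

\begin{lemma}\label{Leib}
We have $\|Hf\|_2\lesssim\|f\|_2$ for periodic $f$. If $f$ and $\alpha$ are fixed and $(h_i)$ is slow, then
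\[
\|H_\alpha(fh_i)-h_iH_\alpha f-G_\alpha f\cdot Hh_i\|_2\to0 .
\]
\end{lemma}

\begin{proof}
Let $\m_j(\xi)=\sum_{2^{j-1}<|n|\le2^j}e(\xi\cdot A(n))/n$ and $\m=\sum_{j\ge0}\m_j$. The spectral measures of a slow sequence concentrate at $0$. By \eqref{expand} and Plancherel's theorem, it suffices to show that $\m$ is bounded, and continuous at $(\beta,0)$ for rational $\beta\notin\Z$.

Let $\tau$ be small, and let $R=\tau^{-C}$ with $C$ large. Suppose that $|\m_j(\xi)|>\tau$ and $2^j\ge R^4$. By Lemma \ref{Weyl}, $\xi=a/q+\zeta$ with $q\le R$ and $2^j|\zeta_1|+4^j|\zeta_2|\le R$. Distinct fractions with denominators at most $R$ are $R^{-2}$-separated, so $a/q$ does not depend on $j$. By \eqref{cancel}, $|\m_j(\xi)|\lesssim R^{-3}+2^j|\zeta_1|+4^j|\zeta_2|$. Thus $\tau\lesssim2^j|\zeta_1|+4^j|\zeta_2|\le R$. It follows that altogether only $O(\log(1/\tau))$ indices satisfy $|\m_j(\xi)|>\tau$. Hence $\sum_j|\m_j|^{1/2}\lesssim1$, and $\m$ is bounded.

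If in addition $|\xi-(\beta,0)|\le R^{-3}$, then for small $\tau$ we must have $a/q=(\beta,0)$. Summation by parts gives $|\m_j(\xi)|\lesssim_\beta R2^{-j}\le R^{-3}$, a contradiction. Therefore $\sum_{2^j\ge R^4}|\m_j|\lesssim\tau^{1/2}$ near $(\beta,0)$, which proves the continuity.
\end{proof}

\begin{lemma}\label{gadget}
There are absolute constants $c_0,t_0\in(0,1)$ with the following property. For every sufficiently small $\gamma>0$ and every large prime $q$ there is a $q$-periodic $g_q\ge0$ such that $u_q=G_0g_q$ is integer-valued, the sequence $(u_q)$ is slow, $\gamma_q=\E g_q=\E u_q$ tends to $\gamma$, and
\[
\E[u_q(u_q-1)]\le\gamma_q^2,\qquad\big|\E[\one_{\{u_q=1\}}\exp(-itHu_q)]\big|\le(1-c_0t^2)\gamma_q\quad\text{for }|t|\le t_0 .
\]
\end{lemma}

\begin{proof}
We work on $(\Z/q\Z)^2$, with unnormalized sums and convolutions. Let
\[
\ell=\lfloor(\gamma q/16)^{1/3}\rfloor,\qquad B=[1,2\ell]\times[1,8\ell^2],\qquad g_q=q\one_B,\qquad\Lambda=A(\Z/q\Z).
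\]
Then $u=u_q=\one_B*\one_\Lambda$ and $\gamma_q=|B|/q$. The equation $A(n)-A(m)=z$ has $q$ solutions if $z=0$, one if $z_1\ne0$, and none otherwise. Hence
\begin{equation}\label{Sidon}
q^2\,\E[(v*\one_\Lambda)(v'*\one_\Lambda)]=q\sum_xv(x)v'(x)+\sum_{x,y:\ x_1\ne y_1}v(x)v'(y).
\end{equation}
Taking $v=v'=\one_B$ gives $\E u^2\le\gamma_q+\gamma_q^2$. Taking $v=v'=\one_B-\one_{B+y}$ shows that $(u_q)$ is slow.

Let $v=1$ on $B\cap\{x_1>\ell\}$, $v=-1$ on the rest of $B$, and $v=0$ elsewhere. Let $u'=v*\one_\Lambda$, so $|u'|\le u$ and $\E u'=0$. On $q$-periodic functions,
\[
Hf(x)=\sum_{0<|n|<q/2}\frac\pi q\cot\Big(\frac{\pi n}q\Big)f(x-A(n)).
\]
For $x\in B$ and $|n|<q/2$, the point $x-A(n)$ lies in $B$ exactly when $x_1-2\ell\le n<x_1$ and $n^2<x_2$. Therefore $vH\one_B\ge0$ everywhere, and $vH\one_B\gtrsim1$ at the points of $B$ with $x_1>3\ell/2$ and $x_2>4\ell^2$. We apply \eqref{Sidon} with $v'=H\one_B$. Since $\sum v=0$, the last sum is minus the sum over $x_1=y_1$, which is $O(\ell^2|B|\log q)=o(q|B|)$. Thus $\E[u'Hu]\gtrsim\gamma$.

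We have $\|Hu\|_2^2\lesssim\gamma$, $\E[u^2\one_{\{u\ge2\}}]\le2\gamma_q^2$ and $\gamma_q-\gamma_q^2\le\PP(u=1)\le\gamma_q$. So, if $\E'$ denotes the expectation conditioned on $\{u=1\}$ and $\gamma$ is small,
\[
\E'|Hu|^2\lesssim1,\qquad\E'[u'Hu]\gtrsim1,\qquad|\E'u'|\lesssim\gamma .
\]
Let $Z$ be the difference of two independent copies of $Hu$ conditioned on $\{u=1\}$. Since $|u'|\le1$ on this set, $\E|Z|\ge\E'[u'Hu]-\E'u'\cdot\E'Hu\gtrsim1$. Also $\E Z^2\lesssim1$. Hence $\PP(c\le|Z|\le1/c)\ge c$ for an absolute $c>0$. For $|t|\le c$ we conclude that $|\E'\exp(-itHu)|^2=\E\cos(tZ)\le1-c^3t^2/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{End}]
Suppose that the weak type inequality holds. Apply it to $f\one_{[-N,N]^2}$, with $f$ periodic and $N$ large. At $x\in[-N/2,N/2]^2$ the sum extends over the symmetric range $n^2\le x_2+N$. Letting $N\to\infty$, we get $\PP(|Hf|>\lambda)\lesssim\E|f|/\lambda$. So we can fix $t\in(0,t_0]$ such that
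\begin{equation}\label{tight}
\varphi(f):=|\E\exp(itHf)|\ge1/2\qquad\text{for all real periodic $f$ with }\E|f|\le2 .
\end{equation}

Let $\psi_\alpha(f)=\E\min(1,|H_\alpha f|)$. Let $\mathcal F_n$ be the class of real functions of mean $1$ which have a period with no prime factor $\le n$. We call a sequence $F_n\in\mathcal F_n$, defined for large $n$, \emph{good} if $\E|F_n|\to1$ and $\psi_\alpha(F_n)\to0$ for every $\alpha\ne0$.

Good sequences exist. Take $F_n=h/\E h$, where $h$ is the indicator of $\{x:x_2\in[0,\pr/n]+\pr\Z\}$ and the prime $\pr$ is large in terms of $n$. By Lemma \ref{Leib} with $f=1$, for $\alpha\ne0$ of order at most $n$ the function $H_\alpha F_n$ is close in $L^2$ to $F_nH_\alpha1$, which vanishes outside a set of density $O(1/n)$.

Suppose that $(F_i)$ is good and $\limsup\varphi(F_i)\le\theta\le1$. We will construct a good sequence for which $\theta$ is replaced by $(1-c_0t^2)\theta$. Repeating this finitely many times contradicts \eqref{tight}.

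Fix a large $n$, let $\gamma=1/n$, and let $\mathcal A$ be the set of $\alpha\ne0$ of order at most $n$. We claim that for every $f\in\mathcal F_n$ with $\E|f|\le2$ there is $f'\in\mathcal F_n$ such that, with an absolute $C$,
\begin{equation}\label{iter}
\begin{split}
\E|f'|&\le(1-\gamma)\E|f|+\gamma+C\gamma^2,\\
\psi_\alpha(f')&\le(1-\gamma)\psi_\alpha(f)+C\gamma^2\qquad\text{for }\alpha\in\mathcal A,\\
\varphi(f')&\le(1-\gamma)\varphi(f)+\gamma(1-c_0t^2)\theta+C\gamma^2 .
\end{split}
\end{equation}
We iterate this claim, starting from $f=1$. The bound $\E|f|\le1+C\gamma$ is preserved. After sufficiently many steps, $\psi_\alpha\le2C\gamma$ for $\alpha\in\mathcal A$ and $\varphi\le(1-c_0t^2)\theta+2C\gamma$. As $n\to\infty$ these functions form the required good sequence. It remains to prove the claim.

{\bf Step 1.} Let $P$ be a period of $f$ with no prime factor $\le n$, and let $\pr$ be a large prime. Partition $\Z/\pr\Z$ into $P^2$ intervals of nearly equal length, indexed by $y\in(\Z/P\Z)^2$. Let $h_y(x)$ be the indicator of the condition that $x_2$ lies in the $y$-th interval, and let
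\[
\tilde f=\sum_yh_y\,f(\cdot+y).
\]
By independence, $\tilde f\in\mathcal F_n$ and $\E|\tilde f|=\E|f|$. We have $Hh_y=0$, because $h_y(x-A(m))$ is even in $m$. By Lemma \ref{Leib}, $H_\alpha\tilde f-\sum_yh_y\,(H_\alpha f)(\cdot+y)\to0$ in $L^2$ as $\pr\to\infty$, and this sum has the same distribution as $H_\alpha f$. Moreover $G_0\tilde f=\sum_yG_0h_y\cdot(G_0f)(\cdot+y)$, and $G_0h_y\to P^{-2}$ in $L^2$ by the bound for quadratic Gauss sums. Since $\E G_0f=1$, we can fix $\pr$ so that
\[
\|G_0\tilde f-1\|_2+|\varphi(\tilde f)-\varphi(f)|+\max_{\alpha\in\mathcal A}|\psi_\alpha(\tilde f)-\psi_\alpha(f)|\le\gamma^2 .
\]

{\bf Step 2.} With $g=g_q$ and $u=u_q$ as in Lemma \ref{gadget}, let
\[
f'=(1-u)\tilde f+gF_i,
\]
where first $q$ and then $i$ are taken large. The periods of $\tilde f$, $g$ and $F_i$ are pairwise coprime, so $f'\in\mathcal F_n$. Since $\E|1-u|\le\E(1-u)^2\le1-\gamma_q+\gamma_q^2$, the first line of \eqref{iter} holds.

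For $\alpha\in\mathcal A$ we have $G_\alpha\tilde f=G_\alpha g=0$, because the order of $\alpha$ is coprime to the periods. We apply Lemma \ref{Leib} to $(1-u)\tilde f$ and \eqref{expand} to $gF_i$, and recall that $H_\beta F_i\to0$ in probability for $\beta\ne0$. Up to errors which are arbitrarily small in probability,
\[
H_\alpha f'=(1-u)H_\alpha\tilde f\quad(\alpha\in\mathcal A),\qquad Hf'=(1-u)H\tilde f-G_0\tilde f\cdot Hu+uHF_i .
\]
We have $\PP(u=0)\le1-\gamma_q+\gamma_q^2$ and $\PP(u\ge2)\le\gamma_q^2$. So the first identity and independence give the second line of \eqref{iter}. In the second identity we replace $G_0\tilde f$ by $1$, at the cost of $O(\gamma^2)$ in $L^1$. By independence,
\[
\varphi(f')\le\PP(u=0)\,\varphi(\tilde f)+\big|\E[\one_{\{u=1\}}\exp(-itHu)]\big|\,\varphi(F_i)+O(\gamma^2).
\]
The last line of \eqref{iter} now follows from Lemma \ref{gadget}.
\end{proof}

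\end{document}
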